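# Negative Modes and Turning Points of Arbitrarily Deformed Non-uniform Black Strings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study static non-uniform black strings analytically in the limit in which the horizon pinches off. Two sign conditions persist along the Gregory–Laflamme branch and yield estimates that are uniform in the deformation λ. With them we follow the branch to λ = ∞ and count its symmetric Euclidean negative modes. In dimensions 5 ≤ D ≤ 9 their number is asymptotic to $\frac1{2\pi}\sqrt{(D-2)(10-D)}\,\ln\lambda$, which is $\frac2\pi\ln\lambda$ in six dimensions. Consequently, either mass, entropy, temperature and relative tension each have infinitely many turning points, or the branch has infinitely many secondary bifurcations. In both cases local uniqueness fails at infinitely many points of the branch.

## 1 Introduction and Summary

The threshold mode of the Gregory–Laflamme (GL) instability [1] of the uniform black string (UBS) gives rise to static non-uniform black strings (NBS). They have been explored perturbatively [2, 3], numerically [3–5] and at large D [6]. Progress along their branch is measured by Gubser's parameter $\lambda=\frac12(R_{\max}/R_{\min}-1)$, formed from the extreme values of the horizon's areal radius.

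Kol [7] proposed that the branch ends at λ = ∞ in a solution whose waist is the Ricci-flat cone over $S^2\times S^{D-3}$. For D < 10 this cone has complex critical exponents [7, 8]. Kalisch and Ansorg [9] reached λ ≈ 200 in six dimensions and found three turning points of each thermodynamic quantity. They suggested that the turns never stop and bring ever more unstable modes. Later computations support this and match the exponents of the cone [10–12], and low-lying Lichnerowicz modes were computed in [13]. These results concern finite λ, and we know of no proof of either suggestion.

Here we treat the whole range of λ without numerical input. We first obtain a curve of exact solutions leading from the GL point to λ = ∞. Our main result is that the number of negative modes obeys

$$\operatorname{ind}g=\Big(\frac\omega\pi+o(1)\Big)\ln\lambda,\qquad \omega=\begin{cases}\frac12\sqrt{(D-2)(10-D)},&5\le D\le9,\\0,&D\ge10.\end{cases}\tag{1}$$

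For D ≤ 9 we deduce that, unless there are infinitely many secondary bifurcations, each thermodynamic quantity turns at least $(\omega/\pi-o(1))\ln\lambda$ times before the deformation λ is reached.

The strategy of combining analytic continuation with a diverging Morse index comes from work on Stokes waves [14, 15] and supercritical elliptic equations [16]. The unstable mode of the cone is known from [7, 17], and Verger [18] proved that the index diverges along Böhm's cohomogeneity-one Einstein metrics. A black string depends on two coordinates, so we must derive the conical behaviour from the field equations. The tool for this is a pair of maximum principles, Eqs. (7) and (8).

We do not exclude secondary bifurcations, and we do not derive the damping rate of the spiral. The modes we count are Euclidean, and no claim is made about time evolution.

## 2 Metric and Charges

Put $m=D-3\ge2$ and set Newton's constant to one. We use the Euclidean section on $\mathbb R^2\times S^1\times S^m$,

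$$g=U^2d\tau^2+\gamma+R^2d\Omega_m^2,\qquad \tau\sim\tau+2\pi .\tag{2}$$

It is invariant under $G=O(2)\times O(m+1)\times\mathbb Z_2$, where $\mathbb Z_2$ reflects the coordinate $z$ of $S^1$. The quotient is a half-strip $\Sigma$ with metric $\gamma$. It is bounded by the horizon $H$, where $U=0$ and $|\nabla U|=1$, and by the mirror lines $\Gamma_0=\{z=0\}$ and $\Gamma_1=\{z=L/2\}$. Horizon points are interior points of the full manifold. We write $\Delta$ for the Laplacian of $g$ and $\Delta_\gamma$ for that of $\gamma$.

Let $C^{k,\alpha}_\delta$ consist of the $G$-invariant tensors whose $j$-th derivatives are $O(r^{-\delta-j})$ for $j\le k$, with the corresponding scale-invariant Hölder bound (computed with the circles unrolled). Fix $\delta=m-\frac54$. A *string* is a smooth Ricci-flat metric (2) which at infinity differs from

$$g_\ell=\ell^2d\tau^2+dr^2+dz^2+r^2d\Omega_m^2$$

by an element of $C^{2,\alpha}_\delta$. Strings related by an equivariant diffeomorphism preserving $\Gamma_0$ are identified. Convergence means convergence of $\ell$ and, in this norm, of suitable representatives. The period $L$ is fixed except when we rescale.

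The inverse temperature is $\beta=1/T=2\pi\ell$, and the entropy $S$ is a quarter of the horizon area. The mass $M$ and relative tension $n$ are the usual asymptotic charges [19]. Since $2\delta>m-1$, the action

$$I(g)=\frac1{16\pi}\lim_{r\to\infty}\Big[\oint(\partial_jg_{ij}-\partial_ig_{jj})\,dS^i-\int\mathrm{Scal}\,dV\Big]$$

is finite and analytic on such metrics, Ricci-flat or not (cf. [20]). Its critical points at fixed $\beta$ are the strings. On them the standard thermodynamic relations, which include Smarr's formula and $dM=T\,dS$, read

$$I=\beta M-S=\frac{1+n}{D-2}\,\beta M=\frac{\beta L\Omega_m}{16\pi}\lim_{r\to\infty}R^{m-1}\big(1-|\nabla R|^2\big),\qquad \frac{\partial I}{\partial\beta}=M.\tag{3}$$

The *index* $\operatorname{ind}g$ is the number of negative eigenvalues of the Lichnerowicz operator $\Delta_L=\nabla^*\nabla-2\mathring R$ on invariant symmetric tensors. Equivalently, it is the index of $Q(h)=\int\langle\Delta_Lh,h\rangle$ on compactly supported ones. Negative modes are transverse and traceless, because trace and divergence intertwine $\Delta_L$ with $\nabla^*\nabla$.

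## 3 Analytical Method

### 3.1 Field equations

Define

$$\varphi=\ln(U/\ell),\quad W=UR^m,\quad w=\ln W,\quad x=1-|\nabla R|^2,\quad p=\nabla\varphi\cdot\nabla\ln R .$$

With Hessians taken on $\Sigma$, the vacuum equations are

$$\Delta\varphi=0,\qquad\Delta\ln R=\frac{m-1}{R^2},\qquad\frac{\nabla^2U}U+m\frac{\nabla^2R}R=\Big(\frac{m(m-1)x}{2R^2}-mp\Big)\gamma.\tag{4}$$

Every string has the following two properties.

**(a)** *We have $|\nabla U|\le1$, $x>0$ and $I>0$.* On a slice $\tau=$ const, Bochner's formula shows that the Laplacian of $|\nabla U|^2$ is at least $\nabla U\cdot\nabla|\nabla U|^2/U$. The maximum principle gives the first claim. The three-dimensional base $U^2d\tau^2+\gamma$ has Ricci tensor $m\nabla^2R/R$, and there Bochner's formula gives (cf. [21])

$$\Delta x-\frac2R\nabla R\cdot\nabla x-\frac{2(m-1)|\nabla R|^2}{R^2}\,x=-2|\nabla^2R|^2 .$$

Since $x\to0$ at infinity and $x=1$ at the corners of $\Sigma$, we get $x>0$. The operator on the left maps $R^{-q}$ to $[(q+2)(q-m+1)(1-x)-q(m-1)x]R^{-q-2}$. So $R^{1-m}+R^{1/2-m}$ is a subsolution for large $R$. Hence $x\ge cR^{1-m}$ there, and $I>0$ by (3).

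**(b)** *We have $p>0$ outside a compact set, locally uniformly in the string, and $U$ has no critical points.* The flux of $\nabla\varphi$ through $r=$ const is $2\pi$ times the horizon area, and $\partial_z\partial_r\varphi=o(r^{-m})$. Thus $\partial_r\varphi=cr^{-m}(1+o(1))$ with $c>0$. As $\operatorname{div}_\gamma(R^m\nabla U)=0$, critical points of $U$ would be isolated and of negative index. The Poincaré–Hopf theorem on the doubled strip, a half-cylinder, excludes them.

Now write $\gamma=e^{2\sigma}|dZ|^2$ and $\partial=\partial_Z$. Where $\nabla W\ne0$, put

$$\zeta=a+ib=\frac{\partial\varphi}{\partial w},\qquad Y=R^2|\nabla w|^2,\qquad\nu=\frac{m(m-1)}Y,\qquad\mu=\frac{m+1}m .$$

Then (4) gives

$$\partial\bar\partial\varphi=-a|\partial w|^2,\qquad\partial\bar\partial w=(\nu-1)|\partial w|^2,\qquad\partial^2w-2\,\partial\sigma\,\partial w=-\Big(\zeta^2+\frac{(1-\zeta)^2}m\Big)(\partial w)^2,$$

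and therefore

$$\bar\partial\zeta=(ib-\nu\zeta)\,\bar\partial w,\tag{5}$$

$$\partial\ln Y=\Big(\nu-\frac{m-1}m-\mu\zeta^2\Big)\partial w.\tag{6}$$

Apply $\partial$ to (5), insert (6) and $\partial\zeta=\overline{\bar\partial\zeta}+2i\,\partial b$, and take the imaginary part:

$$\Delta_\gamma b+(2\nu-1)\nabla w\cdot\nabla b=|\nabla w|^2\Big[\frac\nu m-(1-\nu)^2-\mu\nu(3a^2-b^2)\Big]b .$$

For $u=b/W$ this becomes

$$\mathcal Lu:=\Delta u+2\nu\,\nabla w\cdot\nabla u+\frac{m(m-1)}{R^2}\Big[\nu+\frac{m-1}m+\mu(3a^2-b^2)\Big]u=0.\tag{7}$$

In an orthonormal frame pointing outwards and from $\Gamma_0$ to $\Gamma_1$, we have $u=mR^{m-1}(U_1R_2-U_2R_1)/|\nabla W|^2$. Both $u$ and the coefficients of $\mathcal L$ are smooth across the horizon, and $u$ vanishes on the mirror lines.

Next write $1/\zeta=A-iB$, so that $A=1+mp/|\nabla\varphi|^2$. By (5),

$$\bar\partial(A-iB)=(\nu|\zeta|^{-2}-iB/\zeta)\,\bar\partial\varphi .$$

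At a point where $dA=0$ this determines $dB$. Applying $\partial$ and taking the real part, we find at such a point

$$\begin{aligned}\Delta_\gamma A&=-\nu A|\nabla\varphi|^2\Big[\Big(\nu-\frac{m-1}m\Big)|\zeta|^{-2}+2A^2-\mu\Big]\\&=-\nu A\Big[\frac{m(m-1)x}{R^2}+2(mA+1)p\Big].\end{aligned}\tag{8}$$

The last step uses $\nu(1-x)=\frac{m-1}m|1-\zeta|^2$.

### 3.2 Monotone strings

We call a string *monotone* if $p\ge0$ and $u\ge0$ on $\Sigma$. Then $\nabla W\neq0$ and $|\zeta|\le1$. Moreover $\nu\le2$, because $Y\to\infty$ at $H$, $Y\to m^2$ at infinity, and (6) gives $\nu\le2$ at any critical point of $Y$. So $\mathcal L$ has drift $O(1/R)$ and potential $O(1/R^2)$.

The radius $R$ is non-decreasing along gradient lines of $U$ and of $W$. By (6), $YW^2$ increases along the latter. If $R_H$ is the radius at the foot of such a line, this gives

$$|\nabla W|\ge R_H^{m+1}/R.\tag{9}$$

By the strong maximum principle, either $u\equiv0$, or $u>0$ off the mirror lines with non-zero normal derivative on them. In the first case $\varphi$, $R$ and $Y$ are functions of $w$, so $\gamma=dw^2/|\nabla w|^2+\mathcal Z(w)^2dz^2$. The function $\ln\mathcal Z$ is harmonic and regular at $H$, hence constant, and the metric is a UBS. In the second case $R$ increases along $H$, from $R_{\min}$ at the waist $o=H\cap\Gamma_0$ to $R_{\max}$. Let $\mathcal N$ be the set of non-uniform monotone strings.

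On the UBS of radius $r_0=1$, put $F=2mr^{m-1}-(m+1)$ and $v=Fu$. Then (7) becomes

$$\Delta v+\frac{2(m+1)(m-1)^3}{r^2F^2}\,v=0.\tag{10}$$

The regular $z$-independent solution $1-(m^2-1)/F$ has exactly one zero. So the radial Schrödinger operator in (10) has exactly one negative eigenvalue $-k_{\rm GL}^2$, which is simple and has a positive eigenfunction. This is Kol's master operator [22]: its negative spectrum is that of $\Delta_L$ on invariant tensors of the Euclidean Schwarzschild–Tangherlini metric. Let $g_{\rm GL}$ be the UBS with $2\pi/L=k_{\rm GL}/r_0$.

We shall also use a *narrow strip principle*. Suppose that in some region $|\nabla z|$ is comparable to 1, $|\Delta z|\le C/R$, and $R/L$ is large. Then $\cos(\pi(z-L/4)/L)$ is a supersolution of $\mathcal L$ with values in $[2^{-1/2},1]$, so the maximum principle holds there. This always applies far out, where also $u\to0$.

**Lemma 1.** *The set $\mathcal N$ is open among strings, and its closure is contained in $\mathcal N\cup\{g_{\rm GL}\}$. Every non-uniform string near $g_{\rm GL}$ lies in $\mathcal N$, possibly after the shift $z\to z+L/2$.*

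*Proof.* Limits of monotone strings are monotone. Conversely, let $g_i\to g$ with $g$ monotone. By (b), $p_i>0$ outside a fixed compact set. On that set the negative part of $p_i$ tends to zero, while $x_i$ and $|\nabla U_i|$ stay bounded below. For large $i$, the right side of (8) is therefore negative wherever $A_i<1$. Since $A_i=1$ on $H$, a value below 1 would produce a minimum with $\Delta_\gamma A_i<0$. Hence $p_i\ge0$.

If $g\in\mathcal N$, then $u_i\ge0$ on compact sets by $C^1$ convergence and Hopf's lemma. The narrow strip principle gives $u_i\ge0$ elsewhere.

If $g$ is uniform and the $g_i$ are not, divide $u_i$ by $\sup|u_i|$. By the narrow strip principle, a subsequence converges to a non-zero bounded solution of (7). By (10), this solution is a radial function of one sign times $\sin(2\pi jz/L)$, with $2\pi j/L=k_{\rm GL}/r_0$. If $u_i\ge0$, then $j=1$ and $g=g_{\rm GL}$. If $g=g_{\rm GL}$, then $j=1$, and $u_i$ has one sign as in the previous paragraph. The shift reverses this sign. ∎

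### 3.3 Uniform estimates

Let $\rho$ be the distance from $o$ and $d$ the distance from $H$. In this subsection constants depend only on $D$ and on the order of differentiation.

**Lemma 2.** *Let $g\in\mathcal N$ be scaled so that $R_{\max}=1$. Then:*

1. $|\nabla^j\mathrm{Rm}|\le CR^{-2-j}$.
2. $C^{-1}(R_{\min}+\rho)\le R\le R_{\min}+\rho$.
3. *We have $C^{-1}\le\ell,L\le C$. Outside a set of diameter $C$ there are coordinates in which $\partial^j(g-g_\ell)=O(r^{1-m-j})$.*

*For fixed $L$, the subsets of $\mathcal N\cup\{g_{\rm GL}\}$ defined by $\lambda\le$ const are compact.*

*Proof of 1.* We use a blow-up argument as in [23]. Suppose $\max R^2|\mathrm{Rm}|\to\infty$ along a sequence, and rescale so that $|\mathrm{Rm}|=1$ at the maximum point. Since $|\nabla R|\le1$, on balls of fixed radius we have $R\to\infty$, $\nabla\ln R\to0$ and $|\mathrm{Rm}|\le2$. Interior estimates for Ricci-flat metrics bound $\nabla\mathrm{Rm}$.

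The tensor $\nabla^2R/R$ on the three-dimensional base is a curvature component, so its derivative is bounded. Interpolation along geodesics, with $\nabla\ln R\to0$, shows that it tends to zero. So do $x/R^2$ and the Ricci tensor of the base, which determines the curvature of the base. This contradicts $|\mathrm{Rm}|=1$. Interior estimates give the derivative bounds.

We now introduce *flow coordinates*, consisting of $W$ and a label for its gradient lines. Consider the lines issuing from a piece of $H$ on which $R$ is comparable to 1, labelled by arc length on $H$. For bounded $W$, the metric in these coordinates is uniformly non-degenerate and bounded with all derivatives. Indeed, $R$ does not decrease along the lines, (9) bounds $|\nabla W|$ below, and part 1 controls $\nabla^2U/U$ and $\nabla^2R/R$.

*Proof of 2.* Off $H$, Bochner's formula gives $\Delta|\nabla\varphi|^2\ge2|\nabla\varphi|^4$, because the $\tau\tau$ component of the Hessian of $\varphi$ is $|\nabla\varphi|^2$. The Cheng–Yau cut-off argument [24] yields

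$$|\nabla\varphi|\le C/d.\tag{11}$$

Also $|R\nabla\varphi+m\nabla R|^2=Y\ge1$, so $|\nabla R|\ge1/(2m)$ wherever $d\ge2CR$. For $C'>\max(2C,2m)$, the function $d-C'R$ tends to $-\infty$ and cannot have a positive maximum. Hence $d\le C'R$.

We claim that the length of $H$ from $o$ to any $P\in H$ is at most $CR(P)$. If not, cut $H$ where $R=2^{-j}R(P)$ and subdivide a piece that is long compared with its radius. After rescaling, we obtain horizon segments of diverging length on which $R\to1$.

In flow coordinates centred on these segments, a subsequence converges on $[0,\infty)\times\mathbb R$. The limit has $u\ge0$, and $u=0$ on its horizon. So $u\equiv0$, and the limit is an infinitely long UBS. By Harnack's inequality, the positive functions $u_i$, normalized at the centre, converge to a positive solution of (7) on it. Then the quadratic form of (10) is non-negative, which contradicts the eigenvalue $-k_{\rm GL}^2$. This proves the claim.

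Joining a point to its nearest horizon point now gives $\rho\le CR$. The remaining inequalities follow from $R\ge R_{\min}$ and $|\nabla R|\le1$.

*Proof of 3.* Let $q$ be the maximum of $-\varphi$ on $\{R=2\}$. Since $\Delta R^{1-m}=-(m-1)^2xR^{-m-1}\le0$, we have $0<-\varphi\le q(2/R)^{m-1}$ for $R\ge2$. In particular $-\varphi\le q/2$ on $\{R=4\}$.

By part 2 and Bishop–Gromov, boundedly many balls of radius $1/4$ cover $\{2\le R\le4\}$, and (11) bounds $\nabla\varphi$ on them. Follow the gradient line of $U$ from the maximum point to $\{R=4\}$ through a chain of these balls. This gives $q/2\le C$. Interior estimates then give $\nabla^j\varphi=O(R^{1-m-j})$ for $R\ge3$.

At $R=2$ we have $\ell\le CU\le Cd\le C$. Along $\Gamma_1$ we have $R\ge1$, so $U''=O(U)$ with $U'=1$ at $H$. Hence $\ell\ge C^{-1}$.

Along a gradient line of $w$, Eq. (6) gives

$$\frac{d}{dw}\Big[W^{\frac{m-1}m}(Y-m^2)\Big]=O\big(W^{\frac{m-1}m}R^2|\nabla\varphi|^2\big)=O(R^{1-m}).$$

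Integrating from $R=3$, we find that $Y-m^2$ and $x$ are $O(R^{1-m})$. Then (4) gives $\nabla^2R=O(R^{-m})$. Differentiating (6) and (4) gives the corresponding derivative bounds.

Put $r=(W/\ell)^{1/m}$ and label the gradient lines by arc length $z$ at infinity. Then $\gamma=dr^2/|\nabla r|^2+\mathcal Z^2dz^2$, with $|\nabla r|^2=1+O(r^{1-m})$ and $\partial_r\ln\mathcal Z=O(r^{-m})$. These are the required coordinates for $r\ge r_1$, with $r_1$ a constant.

The shell $r_1\le r\le2r_1$ has volume comparable to $L$ and lies in $\{\rho\le C\}$. Bishop's inequality gives $L\le C$. By the flux identity in (b), the horizon area is at most $CL$. If $L$ were small, $H$ would be short and $R_{\min}\ge1/2$. The flow coordinates would then be controlled on all of $\Sigma$, and the narrow strip principle would force $u\equiv0$. So $L\ge C^{-1}$.

Finally, if $\lambda$ is bounded, then $R_{\min}$ is bounded below, and the flow coordinates are controlled everywhere. Compactness follows from Arzelà–Ascoli, the inequality $\delta<m-1$, and Lemma 1. ∎

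### 3.4 Reduction to finitely many variables

**Lemma 3.** *Let $\hat g$ be a monotone string and $K$ the kernel of $\Delta_L$ on $C^{2,\alpha}_\delta$. The strings near $\hat g$ correspond homeomorphically to the solutions of $\partial_y\mathcal I=0$, for an analytic function $\mathcal I(y,\beta)$ with $y\in K$. At these points $\mathcal I=I$, $\partial_\beta\mathcal I=M$, and*

$$\operatorname{ind}g=\operatorname{ind}\hat g+\operatorname{ind}\partial_y^2\mathcal I.\tag{12}$$

*Proof.* Kato's inequality, the barrier $r^{-\delta'}$ and Schauder estimates show that $\nabla^*\nabla:C^{k+2,\alpha}_{\delta'}\to C^{k,\alpha}_{\delta'+2}$ is an isomorphism for $0<\delta'<m-1$. On invariant vector fields the range of weights is $-1<\delta'<m$, because the radial component feels the potential $m/r^2$ and the $z$-component vanishes on the mirror lines. The curvature term is compact, so $\Delta_L$ is Fredholm of index zero. Since $2\delta>m-1$, its range is the $L^2$-annihilator of $K$.

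Extend $\hat g$ to an analytic family $\hat g_\ell$ asymptotic to $g_\ell$. Let $\mathcal B=\operatorname{div}-\frac12d\operatorname{tr}$ be its Bianchi operator, and put

$$J(g)=I(g)+\frac1{32\pi}\int|\mathcal Bg|^2\,dV_{\hat g_\ell}.$$

The map $\xi\mapsto\mathcal B(\pounds_\xi g)$ is close to $-\nabla^*\nabla$, and so is invertible with weight $\delta-1$. Hence every nearby string can be put in the gauge $\mathcal Bg=0$. This representative is unique, since an equivalence preserves the flow coordinates and is therefore close to the identity. Conversely, varying $J$ along $\pounds_\xi g$ shows that its critical points satisfy $\mathcal Bg=0$, and so are Ricci-flat.

With $h^\circ$ the traceless part of $h$, the Hessian of $32\pi J$ at $\hat g$ is

$$Q(h^\circ)-\frac{D-2}{2D}\int|\nabla\operatorname{tr}h|^2 .\tag{13}$$

Its kernel is $K$. Lyapunov–Schmidt reduction along a fixed complement $K'$ of $K$ produces $\mathcal I$, and (3) gives its value and $\beta$-derivative.

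Every form close to (13) is non-degenerate on $K'$. It thus has a Schur complement on $K$, with the same nullity as the form. For the Hessian of $J$ at a nearby string $g$, this complement is $\partial_y^2\mathcal I$. Deform the operator and the inner product in the gauge term linearly into those of $g$. At each stage the pure gauge tensors split off as a non-degenerate block, and what remains is $\delta^2I$ modulo gauge. So the nullity of the Schur complement is constant during the deformation, and hence so is its index.

At the end the form is (13) for $g$. After identifying the tensor bundles isometrically, its trace block is non-degenerate and decoupled from $K$. Additivity of inertia in the traceless block gives (12). ∎

## 4 Results

### 4.1 The branch

**Theorem 1.** *For every $D\ge5$ there is an injective, piecewise analytic curve of strings $g_s$, $s\in[0,\infty)$, with $g_0=g_{\rm GL}$, $g_s\in\mathcal N$ for $s>0$, and $\lambda(g_s)\to\infty$.*

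*Proof.* Apply Lemma 3 at $g_{\rm GL}$, taking the uniform strings for $\hat g_\ell$. By Birkhoff's theorem there is no $z$-independent zero mode at fixed $\ell$. So $K$ is spanned by the Schwarzschild negative mode times $\cos(2\pi z/L)$. Its eigenvalue $(2\pi/L)^2-k_{\rm GL}^2/r_0^2$ crosses zero transversally. Hence $\partial_y\mathcal I=y\,\mathcal G(y,\beta)$ with $\partial_\beta\mathcal G\neq0$, and the nearby NBS form an analytic arc. The shift acts by $y\to-y$. By Lemma 1, exactly one half of the arc lies in $\mathcal N$.

Call a string *regular* if $\partial_y\mathcal I$ is a submersion in $(y,\beta)$ there. This means that the linearized solutions, with $\beta$ free, form a line modulo gauge, so it does not depend on the chart. The half-arc just found is regular.

In any chart, consider the irreducible components of the complexified germ $\{\partial_y\mathcal I=0\}$ that contain regular points. They are curves, finite in number and regular away from the centre. By Puiseux's theorem, each has either no real half-branch or two, which together form an analytically parametrized arc (cf. [15]).

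By Lemma 1, the closure of the regular strings of $\mathcal N$ is thus a locally finite graph. The vertex $g_{\rm GL}$ has degree one, and all other vertices have even degree. A compact graph cannot have exactly one odd vertex. So the component of $g_{\rm GL}$ contains an injective ray that leaves every compact set. By Lemma 2, $\lambda\to\infty$ along it. ∎

### 4.2 Negative modes

**Theorem 2.** *Formula (1) holds uniformly for $g\in\mathcal N$ as $\lambda\to\infty$.*

*Proof.* Scale to $R_{\max}=1$, so that $\ln(1/R_{\min})=\ln\lambda+O(1)$. Let $\mathcal C$ be Kol's cone,

$$d\rho^2+\frac{\rho^2}{m+1}\big(d\Omega_2^2+(m-1)\,d\Omega_m^2\big).$$

*Step 1: almost every scale is conical.* Fix $\Lambda,\varepsilon>0$. Call $t\in[\ln R_{\min},0]$ *good* if the region $e^t\le R\le e^{t+\Lambda}$, rescaled by $e^{-t}$, is equivariantly $\varepsilon$-close in $C^2$ to the corresponding annulus of $\mathcal C$. We claim that the other values of $t$ are covered by $N(\Lambda,\varepsilon)$ unit intervals, with $N$ independent of $g$.

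The ratio $\operatorname{vol}B(\rho)/\rho^D$ about a point of the waist is non-increasing. By Lemma 2(3) and Bishop's inequality, it lies between two positive constants for $\rho\le C$. If the claim failed, we could therefore choose strings $g_i$ and bad values $t_i$ with the following properties: $R_{\min}\ll e^{t_i}\ll1$, and the ratio becomes constant on every bounded range of $\ln\rho-t_i$.

By the Cheeger–Colding theorem [25], a limit of manifolds with $\mathrm{Ric}\ge0$ whose volume ratio is a positive constant is a metric cone. So the rescaled strings subconverge to a cone. By Lemma 2(1, 2) and the volume bound, the convergence is smooth and equivariant away from the vertex.

The link is a closed Einstein manifold with metric $d\theta^2+f_1(\theta)^2d\tau^2+f_2(\theta)^2d\Omega_m^2$. Here $f_2>0$ by Lemma 2(2), and the ends of the $\theta$-interval are the limits of $H$ and $\Gamma_0$. Equality of the $\theta\theta$ and $\tau\tau$ Ricci curvatures gives $(f_2'/f_1)'=0$. At the mirror end $f_2'=0$ and $f_1>0$, so $f_2$ is constant. The remaining Einstein equations and regularity at $H$ identify the cone with $\mathcal C$. This contradicts the choice of $t_i$.

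*Step 2: the spectrum of the cone.* In orthonormal frames parallel along rays, write $h=\rho^{-(m+1)/2}\kappa$ and $t=\ln\rho$. Then

$$Q(h)=\int\big(\|\partial_t\kappa\|^2+\langle\kappa,\mathcal A\kappa\rangle\big)\,dt,$$

where $\mathcal A$ is a self-adjoint elliptic operator on the link.

A negative eigenvalue of $\mathcal A$ gives a solution of $\Delta_Lh=0$ that is homogeneous of non-real degree. Its trace and divergence are annihilated by $\nabla^*\nabla$. They vanish, because the angular part of $\nabla^*\nabla$ is non-negative and permits only real degrees. The same argument then applies to the one-form $h(\rho\partial_\rho,\cdot)$, since $\nabla(\rho\partial_\rho)$ is the identity and the curvature annihilates $\partial_\rho$.

So $\kappa$ is a transverse traceless tensor on $S^2\times S^m$. On such tensors $\mathcal A=\nabla^*\nabla-2\mathring R+(m+1)^2/4$, with the operators of the link. An invariant tensor is a traceless tensor on $S^2$ plus functions on $S^2$ times the two factor metrics. The operator $\nabla^*\nabla-2\mathring R$ is positive on the first part. On the functions it acts as $-\Delta_{S^2}-2(m+1)$, and the first non-zero eigenvalue of $-\Delta_{S^2}$ is $2(m+1)$.

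The only candidate is therefore $\frac12g_{S^2}-\frac1mg_{S^m}$, with eigenvalue $(m+1)^2/4-2(m+1)$. Thus for $D\le9$ the operator $\mathcal A$ has the single negative eigenvalue $-\omega^2$. For $D\ge10$ it has none.

*Step 3: counting.* On an annulus of $\mathcal C$ of logarithmic length $\Lambda$, the Dirichlet eigenvalues are $(\pi j/\Lambda)^2$, $j\ge1$, plus the eigenvalues of $\mathcal A$. At least $\Lambda\omega/\pi-1$ of them are negative, and this persists on good regions when $\varepsilon$ is small. There are $\Lambda^{-1}\ln\lambda-O(1)$ disjoint good regions. Letting first $\lambda$ and then $\Lambda$ tend to infinity gives the lower bound in (1).

For the upper bound, cover $[\ln R_{\min},0]$ by intervals of length $\Lambda=l^2+l$ with overlaps of length $l$, and extend the last one to infinity. Choose functions $\chi_i(\ln R)$ subordinate to them, with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le C(lR)^{-2}$. The identity

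$$Q(h)=\sum_i Q(\chi_ih)-\int\sum_i|\nabla\chi_i|^2\,|h|^2$$

bounds $\operatorname{ind}g$ by the sum of the Dirichlet indices of the pieces, each with the last term included.

For large $l$ and small $\varepsilon$, only non-positive eigenvalues of $\mathcal A$ matter on a good piece. Such a piece contributes at most $\Lambda(\omega+C/l)/\pi$. The number of remaining pieces is bounded independently of $g$. Each has bounded index, because its geometry is bounded after rescaling. On the unbounded piece we also use Hardy's inequality, which dominates the curvature $O(r^{-m-1})$ far out. Hence

$$\limsup_{\lambda\to\infty}\frac{\operatorname{ind}g}{\ln\lambda}\le\Big(1+\frac1l\Big)\frac{\omega+C/l}\pi ,$$

and $l\to\infty$ completes the proof. ∎

### 4.3 Turning points

A *turning point* of a quantity is a strict local extremum along the curve of Theorem 1. A point $g_s$ with $s>0$ is a *secondary bifurcation* if each of its neighbourhoods contains strings that are not on the curve.

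**Theorem 3.** *Let $5\le D\le9$. At least one of the following holds.*

- *The curve has infinitely many secondary bifurcations.*
- *Each of $T$, $M$, $S$ and $n$ has at least $(\omega/\pi-o(1))\ln\lambda(g_s)$ turning points on $[0,s]$ as $s\to\infty$, and hence infinitely many.*

*In either case, for each of these four quantities, there are points of the curve with arbitrarily large $\lambda$ such that every neighbourhood contains two inequivalent NBS with the same $L$ and the same value of that quantity.*

*Proof.* Suppose that a tail of the curve is free of bifurcations. Near each point of the tail, the strings form a single analytically parametrized arc, regular off a discrete set. So each quantity is either constant on the tail or piecewise strictly monotone. Since $dM=T\,dS$, it suffices to treat $X=T,M,n$.

In a chart, use the following families $f_E$. The last one is defined because $I>0$.

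| $X$ | variables | $f_E$ | $E$ at a critical point |
|---|---|---|---|
| $T$ | $y$ | $\mathcal I(y,E)$ | $\beta$ |
| $M$ | $y,\beta$ | $\mathcal I-E\beta$ | $M$ |
| $n$ | $y,\beta$ | $\ln\mathcal I-E\ln\beta$ | $(D-2)/(1+n)$ |

By (3), the critical points of $f_E$ are the strings with a prescribed value of $X$. They are non-degenerate at regular points where $dX/ds\ne0$. At such points put $\iota_X=\operatorname{ind}\hat g+\operatorname{ind}\operatorname{Hess}f_E$.

By (12), $\iota_T=\operatorname{ind}g$. In the other two cases, a Schur complement in the variable $\beta$ shows that $\iota_X=\operatorname{ind}g+1$ if $d\beta/ds=0$ or $dE/d\beta<0$, and that $\iota_X=\operatorname{ind}g$ otherwise. In particular, $\iota_X$ is independent of the chart.

Let $X$ be non-constant. Each point of the tail is an isolated critical point of some $f_{E_0}$. The Conley index of the gradient flow in an isolating neighbourhood does not change for $E$ near $E_0$ [26]. There are two cases.

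- If $X$ is monotone through the point, there is one critical point for each $E$. So $\iota_X$ is the same on both sides.
- If $X$ turns, there are no critical points on one side of $E_0$ and two on the other. The Conley index is trivial. By the Morse relations, the two points have indices differing by one and are joined by a gradient line. In particular, their critical values differ.

So $\iota_X$ changes only at turning points, and by one at each. Theorem 2 gives the stated count.

It remains to show that no $X$ is constant. At a regular point $(d\beta,dM)\ne0$: if $d\beta=0$, the tangent spans the kernel of $\partial_y^2\mathcal I$, and the submersion property gives $dM\ne0$. Now integrate $dI=M\,d\beta$.

- If $T$ were constant, $I$ would be constant and $M$ would not. At a turning point of $M$, the two critical values $I-E\beta$ would agree.
- If $M$ or $n$ were constant, $T$ would not be, and $I$ would be a function of $\beta$ alone. At a turning point of $T$, the two critical values would agree.

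Both conclusions contradict the second case above. This proves the alternative.

The last assertion is clear at turning points. Bifurcations are non-regular, so they form a discrete set, and $\lambda$ is unbounded on it if it is infinite. At each of them the curve selection lemma supplies a third analytic half-branch. Either $X$ is constant on one of the three half-branches, or two of them leave towards the same side in $X$. In both cases $X$ is not locally injective. ∎

In six dimensions $\omega=2$, so on average one negative mode is gained whenever $\lambda$ grows by the factor $e^{\pi/2}\approx4.8$. At $\lambda=200$ the leading term of (1) is about 3.4. Although (1) is only asymptotic, this is consistent with the three turning points found in [9].
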